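\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Top}{top}

\title[Dynamical spectra of negatively curved surfaces]{Continuity of Hausdorff dimension across dynamical Lagrange and Markov spectra of arbitrary negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

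\begin{abstract}
Let $\Lambda$ be any basic set of the geodesic flow of any negatively curved surface, or of any volume-preserving flow in dimension three. We show that, for an open and dense set of functions $f$, the parts below $t$ of the Lagrange and Markov spectra of $f$ on $\Lambda$ have the same Hausdorff dimension, and that this dimension is continuous in $t$. The flow is not perturbed, and $\Lambda$ may be the whole unit tangent bundle of a closed surface.

In constant curvature the conclusion holds for every Morse function on a closed surface, and for the cusp height on every noncompact surface of finite area.
\end{abstract}

\maketitle

\section{Introduction}

Cerqueira, Moreira and Roma\~na \cite{CMR} carried the continuity theorem of \cite{CMM} over from surface diffeomorphisms to geodesic flows. Their result concerns generic metrics, basic sets of dimension less than two, and a dense set of functions. The purpose of this paper is to remove the hypotheses on the metric and on the basic set, and to obtain an open and dense set of functions.

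\subsection{Dynamical Markov and Lagrange spectra}

Let $\phi=(\phi^s)_{s\in\R}$ be a flow on a manifold $M$, let $\Lambda$ be a closed invariant set, and let $f:M\to\R$ be continuous. For $z\in\Lambda$ put
$$m_f(z)=\sup_{s\in\R}f(\phi^sz),\qquad \ell_f(z)=\limsup_{s\to+\infty}f(\phi^sz).$$
The finite values of $m_f$ form the \emph{Markov spectrum} $M_f$, and those of $\ell_f$ form the \emph{Lagrange spectrum} $L_f$. Writing $\dim$ for Hausdorff dimension, we set
$$\Lambda_t=\{z\in\Lambda:m_f(z)\le t\},\qquad d_f(t)=\max\{0,\dim\Lambda_t-1\}.$$

\subsection{Statement of the main results}

We call $\phi$ \emph{conservative} if $\dim M=3$ and $\phi$ is generated by a nowhere vanishing $C^3$ vector field $X$ preserving a $C^2$ volume form. The geodesic flow of any complete $C^4$ metric on a surface is conservative.

\begin{theorem}\label{t.A}
Let $\Lambda$ be a compact locally maximal hyperbolic set of a conservative flow. There is an open set $\cH\subset C^2(M,\R)$, whose intersection with $C^k(M,\R)$ is dense in $C^k(M,\R)$ for every $2\le k\le\infty$, with the following property. For $f\in\cH$, the function $d_f$ is continuous and
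\begin{equation}\label{e.main}
\dim\big(L_f\cap(-\infty,t)\big)=\dim\big(M_f\cap(-\infty,t)\big)=\min\{1,d_f(t)\}
\end{equation}
for all $t\in\R$.
\end{theorem}

In constant curvature, functions defined on the surface need no perturbation.

\begin{theorem}\label{t.B}
Let $\Gamma<\mathrm{PSL}_2(\R)$ be discrete, and let $\phi$ be the geodesic flow on $\Lambda=M=\Gamma\backslash T^1\mathbb H^2$. Let $u:\mathbb H^2\to\R$ be $\Gamma$-invariant, with sublevel sets that are compact modulo $\Gamma$, and locally equal to the maximum of finitely many $C^2$ Morse functions. If $f$ is the lift of $u$ to $M$, then $d_f$ is continuous and \eqref{e.main} holds for all $t\in\R$.
\end{theorem}

This applies to all Morse functions on closed hyperbolic surfaces. It also applies to every non-uniform lattice, with $u$ the largest Busemann height in a $\Gamma$-invariant family of horoballs at the parabolic points. For $\Gamma=\mathrm{PSL}_2(\Z)$ and $u(z)=\log\max_\gamma 2\,\mathrm{Im}(\gamma z)$, one recovers Moreira's theorem \cite{Mo} on the equality and continuity of the dimensions for the classical spectra.

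Besides \cite{CMR}, the closest earlier work is that of Lima, Moreira and Villamil \cite{LMV}. They removed the restriction on the dimension for surface diffeomorphisms, and proved the analogue of \eqref{e.main} for a residual set of conservative diffeomorphisms and a residual set of functions. Theorem \ref{t.A} improves this to all smooth conservative diffeomorphisms and an open and dense set of functions (Remark \ref{r.diffeo}).

Theorem \ref{t.A} fails if one asks for all smooth functions, or if one drops conservativity (Remarks \ref{r.f} and \ref{r.vol}). We do not know whether Theorem \ref{t.B} extends to every metric of variable negative curvature.

\section{Proof of the main results}

We first show that typical orbits of a measure of positive entropy approach the top level of $f$ on its support only subexponentially fast. The underlying principle, that closeness to a level set costs entropy, is that of the critical windows of \cite{LMV}. Katok's construction \cite{Ka} then gives large horseshoes strictly below the top level. As in \cite{Mo,MR}, inserting one high excursion places in $L_f$ the image of a product of two Cantor sets. We bound its dimension using a theorem of Hochman and Shmerkin \cite{HS} when the multipliers do not resonate, and a theorem of Orponen \cite{Or} when they do. The latter, cited from a preprint, is used only in Lemma \ref{l.res} and is not needed for Theorem \ref{t.B}.

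The following assumptions hold in both theorems, and we keep them throughout. The flow is conservative. Every compact invariant subset of $\Lambda$ is hyperbolic and has a neighbourhood whose complete orbits all lie in $\Lambda$. The function $f$ is locally Lipschitz and the sets $\Lambda\cap\{f\le t\}$ are compact.

\subsection{Reduction to cross sections}

Fix $\alpha=9/10$, and let $Y\subset\Lambda$ be compact and invariant. The weak stable and unstable bundles of $Y$ extend to $C^{1+\alpha}$ plane fields on a neighbourhood $O$ of $Y$, which contain $X$ and are invariant along orbit segments in $O$. This is the $C^r$ section theorem \cite[\S3]{HPS}, applied to the action of the flow on planes containing $X$, cut off away from $Y$. Every exponent below $2$ is allowed because, by conservativity, the fibres are contracted at twice the rate of contraction of the base. For Theorem \ref{t.A} we fix these extensions once, with $Y=\Lambda$. For Theorem \ref{t.B} we use the actual weak foliations. We let $\lambda>0$ be a strict lower bound for the rates of hyperbolicity on $O$.

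A \emph{box} is a small flow box $\phi^{(-\eps,\eps)}\Sigma\subset O$ over a smooth transverse disc $\Sigma$. The plane fields cut out two foliations of $\Sigma$. Thus $\Sigma$ has $C^{1+\alpha}$ coordinates $(x,y)$ in which unstable leaves are horizontal and stable leaves are vertical, and the box has coordinates $(x,y,s)$. Poincar\'e maps preserve both foliations and the area form
$$\omega=\iota_X\mathrm{vol}=w(x,y)\,dx\wedge dy,$$
where $w$ is $C^\alpha$ and nowhere zero.

For an ergodic measure $\mu$ of compact support, let $h(\mu)$ be its entropy and $\chi(\mu)$ its positive Lyapunov exponent. Put
$$\Delta(Y)=\sup_{\supp\mu\subset Y}\frac{h(\mu)}{\chi(\mu)},\qquad D(t)=\Delta(\Lambda_t),$$
with $\Delta(\emptyset)=0$. The next bound is standard.

\begin{lemma}\label{l.box}
The upper box dimension of $Y\cap\Sigma$ is at most $2\Delta(Y)$, and that of $Y$ is at most $1+2\Delta(Y)$.
\end{lemma}

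\begin{proof}
Let $\psi=\log\|D\phi^1|E^u\|>0$, in an adapted metric, and let $\xi>\Delta(Y)$. By the variational principle, $-\xi\psi$ has negative pressure for $\phi^1|Y$. So, for a fixed small $\rho$, the sums of $e^{-\xi S_n\psi}$ over $(n,\rho)$-separated sets are bounded independently of $n$.

Given a small $r>0$ and $z\in Y$, let $p$ and $q$ be the least integers for which the sums of $\psi$ over the previous $p$ and the next $q$ iterates of $z$ exceed $\log(1/r)$. There are $O(\log^2r)$ possible pairs $(p,q)$. Among the points with a given pair, a set that is $\rho$-separated over the time interval $[-p,q]$ has $O(r^{-2\xi})$ elements. By bounded distortion and conservativity, two points that are not so separated are $O(r)$-close after a time shift $O(\rho)$. Hence $Y$ is covered by $O(r^{-2\xi}\log^2r)$ tubes of radius $O(r)$ around short orbit arcs.
\end{proof}

\subsection{Upper semicontinuity}

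We call $z\in\Lambda$ a \emph{summit}, of \emph{level} $f(z)$, if $f(z)=m_f(z)$.

\begin{proposition}\label{p.upper}
The function $D$ is nondecreasing and right continuous, and
$$\dim\big(L_f\cap(-\infty,t)\big)\le\dim\big(M_f\cap(-\infty,t)\big)\le\min\{1,2D(t)\}.$$
\end{proposition}

\begin{proof}
If $t_n\downarrow t$, limits of invariant measures on $\Lambda_{t_n}$ are carried by $\Lambda_t$. The exponent is continuous in the measure and the entropy is upper semicontinuous \cite{Bo}. Ergodic decomposition then gives $\lim D(t_n)\le D(t)$.

Maximizing $f$ on an $\omega$-limit set or on an orbit closure shows that every element of either spectrum is the level of a summit. Hence $L_f\subset M_f$. Moreover, $M_f\cap(-\infty,t)$ is covered by the images of finitely many sets $\Lambda_t\cap\Sigma$ under the Lipschitz function $q\mapsto\max_{|s|\le1}f(\phi^sq)$. Apply Lemma \ref{l.box}.
\end{proof}

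\subsection{Description of $\cH$}

In the setting of Theorem \ref{t.A}, fix a finite cover of $\Lambda$ by boxes. On each section $\Sigma$ choose $C^{1+\alpha}$ vector fields $U$ and $V$, tangent to the unstable and stable leaves respectively, with $\omega(U,V)=1$. Write $[U,V]=c_1U+c_2V$. For a $C^2$ function $H$ on $\Sigma$, put $P=UH$, $Q=VH$ and
$$\tau(H)=\big(Q\,UP-P\,UQ+2c_2PQ,\ \ Q\,VP-P\,VQ+2c_1PQ\big).$$
This vector measures the derivative of the slope $[P:Q]$ for the Kanai connection \cite{Kn} of the two foliations. We shall only use the formula.

Give the box the $C^3$ coordinates $(q,s)\mapsto\phi^sq$. At a point $z=(q,s)$ with $f_{ss}\ne0$, let $\tau_f(z)$ be the value of $\tau$ on the $2$-jet at $q$ with differential $f_q$ and Hessian $f_{qq}-f_{qs}\otimes f_{qs}/f_{ss}$. Suppose that $f_s(z)=0>f_{ss}(z)$. Then the local maximum of $f$ along nearby orbits is a $C^2$ function $H$ on $\Sigma$ with exactly these derivatives, so that $\tau_f(z)=\tau(H)(q)$.

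We say that $f$ \emph{twists} at $z$ if $f_{ss}(z)<0$ and $\tau_f(z)\ne0$ in at least one of the boxes containing $z$. This is an open condition on $z$ and the $2$-jet of $f$.

\begin{definition}
A $C^2$ function $f$ belongs to $\cH$ if its critical points in $\Lambda$ are nondegenerate and there is $t_0\in\R$ such that:
\begin{itemize}
\item[(i)] $f$ twists at every summit of level at most $t_0$;
\item[(ii)] either $D(t_0)>1/2$ or $t_0>\max_\Lambda f$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l.sard}
Let $f$ be $C^\infty$ near $\Lambda$, and let $Y\subset\Lambda$ be compact, with upper box dimension less than $3\alpha$. There are arbitrarily small, compactly supported, smooth functions $g$ such that $f+g$ twists at each of its summits lying in $Y$.
\end{lemma}

\begin{proof}
Let $g$ range over a finite-dimensional space of such functions whose $3$-jets span all $3$-jets at each point of $\Lambda$, and write $\tilde f=f+g$. In each box consider three systems, each of three equations in $(z,g)$:
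$$d\tilde f=0;\qquad X\tilde f=X^2\tilde f=X^3\tilde f=0;\qquad X\tilde f=0,\ \tau_{\tilde f}=0.$$
The last one is considered only where $\tilde f_{ss}\ne0$ and $\tilde f_q\ne0$.

Each system is locally $\alpha$-H\"older in $z$ and is a smooth submersion in $g$. For the last one, note that adding a symmetric form $\mathcal B$ to $\tilde f_{qq}$ leaves $X\tilde f$ unchanged and adds $(\mathcal B(U,v),\mathcal B(V,v))$ to $\tau_{\tilde f}$, where $v=QU-PV\ne0$.

Locally on the solution set, three coordinates of $g$ are therefore $\alpha$-H\"older functions of $z$ and of the remaining coordinates. When the latter are fixed, the image of $Y$ has dimension less than $3$. By Fubini's theorem, for almost every $g$ none of the systems has a solution in $Y$.

At a summit we have $X\tilde f=0$ and $X^2\tilde f\le0$, and $X^2\tilde f=0$ would force $X^3\tilde f=0$. So at a summit in $Y$ we obtain successively $\tilde f_q\ne0$, $\tilde f_{ss}<0$ and $\tau_{\tilde f}\ne0$.
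\end{proof}

\subsection{Slow approach to the top level}

We call $f$ \emph{admissible} if, near each point of $\Lambda$, it is the maximum of finitely many $C^2$ functions, called \emph{sheets}, with the following property: at each critical point of a sheet in $\Lambda$, its Hessian has rank at least two and does not have $X$ in its kernel. Functions whose critical points in $\Lambda$ are nondegenerate are admissible. So are the functions of Theorem \ref{t.B}, for which the kernels are vertical.

From now until the end of \S\ref{ss.lagrange}, $f$ is admissible and $\mu$ is an ergodic measure with compact support $Z\subset\Lambda$, entropy $h>0$ and exponent $\chi$. We put $t_1=\max_Zf$. A Borel function $v:Z\to[0,\infty]$ is \emph{tempered} if $\sup_{s\in\R}(v(\phi^sz)-\eps|s|)<\infty$ for almost every $z$ and all $\eps>0$.

\begin{proposition}\label{p.slow}
The function $\log^+\big(1/(t_1-f)\big)$ is tempered.
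\end{proposition}

The proof uses two lemmas. The first is a form of a result of Tanny \cite{Ta}.

\begin{lemma}\label{l.tanny}
If $v(\phi^sz)=o(s)$ as $s\to+\infty$ for almost every $z$, then $v$ is tempered. The same holds for $s\to-\infty$.
\end{lemma}

\begin{proof}
Put $\Phi(z)=\sup_{s\ge0}(v(\phi^sz)-s)$. For almost every $z$, $\Phi(\phi^nz)$ is finite for all large $n$, so $\Phi<\infty$ almost everywhere. Since $\Phi\circ\phi^1-\Phi\le1$, Birkhoff's theorem shows that $\Phi(\phi^nz)/n$ has limits, possibly infinite, as $n\to\pm\infty$. They vanish by recurrence. Finally, $v(\phi^sz)\le\Phi(\phi^{\lfloor s\rfloor}z)+1$.
\end{proof}

Let $B_n(z,\rho)$ be the set of points whose orbit stays $\rho$-close to that of $z$ during $[0,n]$. The Brin--Katok theorem \cite{BK} gives the following. For $\gamma>0$, for all small $\rho_1$ and all $0<\rho<\rho_1$, there are $n_0$ and a set $G$ with $\mu(G)>1-\gamma$ such that
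\begin{equation}\label{e.BK}
\mu(B_n(z,\rho))\ge e^{-(h+\gamma)n},\qquad\mu(B_n(z,\rho_1))\le e^{-(h-\gamma)n}
\end{equation}
for $z\in G$ and $n\ge n_0$.

Cover $Z$ by finitely many boxes, such that $f$ is a maximum of sheets on a slightly larger copy of each. A Borel subset of $Z$ is \emph{$\delta$-thin} if it lies in one of these boxes and any two of its points with $|y-y'|\le\delta^2$ satisfy $|x-x'|\le\delta$.

\begin{lemma}\label{l.thin}
For $0<\eps<\lambda/2$ there is $\gamma_0>0$ with the following property. If, for large $n$, $W_n$ is a union of at most $e^{\gamma_0n}$ sets that are $e^{-\eps n}$-thin, then for almost every $z$ the arc $\phi^{[n-1,n]}z$ misses $W_n$ for all large $n$.
\end{lemma}

\begin{proof}
Let $\rho$ be small and $n$ large. Suppose that $z'\in B_n(z,4\rho)$, and that $z,z'\in Z$ visit the same $e^{-\eps n}$-thin set at times in $[n-1,n]$ differing by at most $\rho$. At these visits, hyperbolicity gives $|y-y'|\le Ce^{-\lambda n}\le e^{-2\eps n}$, and hence $|x-x'|\le e^{-\eps n}$. The two orbits therefore stay $C\rho$-close until time $(1+\kappa)n$, where $\kappa>0$ depends only on $\eps$ and the flow.

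Put $\gamma_0=\kappa h/2$, and use \eqref{e.BK} with $C\rho<\rho_1$. The set $G$ is covered by at most $e^{(h+\gamma)n}$ balls $B_n(\cdot,2\rho)$. Cut $[n-1,n]$ into $O(1/\rho)$ intervals of length at most $\rho$. Given a ball, an interval and a thin set, the points of $G$ making the corresponding visit lie in a single ball $B_{\lfloor(1+\kappa)n\rfloor}(z,\rho_1)$ with $z\in G$. So the set of points of $G$ visiting $W_n$ during $[n-1,n]$ has measure
$$O\big(e^{(h+\gamma)n}e^{\gamma_0n}e^{-(h-\gamma)(1+\kappa)n}\big).$$
This is summable for small $\gamma$. Apply the Borel--Cantelli lemma and let $\gamma\to0$.
\end{proof}

Reversing time gives the same lemma for backward orbits, with $x$ and $y$ exchanged.

\begin{proof}[Proof of Proposition \ref{p.slow}]
Fix a box and a sheet $g$ on it, so that $g\le t_1$ on $Z$. Functions defined on part of $Z$ are extended by zero. It suffices to show that $v=\log^+(1/(t_1-g))$ is tempered.

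We first show that $\log^+(1/|dg|)$ is tempered. Let $p\in Z$ be a critical point of $g$. By admissibility, there are two partial derivatives of $g$, in a smooth chart, whose differentials at $p$ are independent and do not both vanish on $X$. Their common zeros form a $C^1$ curve which is not tangent to $X$ at $p$. Near $p$, the set $\{|dg|\le\delta^2\}$ lies within $O(\delta^2)$ of this curve. Along the curve, either $x$ is a Lipschitz function of $y$, or conversely. So for small $\delta$ the part of this set in $Z$ is $\delta$-thin, for the flow or for its inverse. By Lemmas \ref{l.thin} and \ref{l.tanny}, the restriction of $\log^+(1/|dg|)$ to a neighbourhood of $p$ is tempered. The claim follows by compactness.

Now split the box into three classes, according to which of $|g_x|,|g_y|,|g_s|$ is largest, and use this maximum as the norm $|dg|$. Fix $\eps$ and $\gamma_0$ as in Lemma \ref{l.thin}, for both directions of time. Take $0<\gamma'<\min\{\gamma_0/4,\eps/2\}$ and put
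$$\delta=e^{-\eps n},\quad r=e^{-\gamma'n},\quad W_n=\{z\in Z: t_1-g(z)\le\delta^2,\ |dg(z)|\ge r\}.$$
Cut the box into $O(r^{-3/\alpha})\le e^{\gamma_0n}$ cubes of side $cr^{1/\alpha}$, on each of which $dg$ varies by at most $r/2$.

For large $n$, no point of $W_n$ is in the class of $g_s$. Indeed, moving such a point along its orbit would raise $g$ by at least $cr^{1+1/\alpha}/2>\delta^2$.

Let $(x,y,s)$ and $(x',y',s')$ be points of $W_n$ in the class of $g_x$, in the same cube, with $|y-y'|\le\delta^2$. On this cube $g_x$ has constant sign, so we may assume $(x'-x)g_x\ge0$. The point $(x',y',s)$ belongs to $Z$, whence
$$t_1\ge g(x',y',s)\ge t_1-\delta^2+\tfrac r2|x'-x|-C\delta^2.$$
Thus $|x'-x|\le\delta$ for large $n$, and this part of $W_n$ is a union of at most $e^{\gamma_0n}$ sets that are $\delta$-thin.

By the first step, a typical orbit has $|dg|\ge r$ at its visits to the box during $[n-1,n]$, for large $n$. By Lemma \ref{l.thin}, the restriction of $v$ to the classes of $g_x$ and $g_s$ is then at most $2\eps n$ at these times. As $\eps$ is arbitrary, this restriction is tempered by Lemma \ref{l.tanny}. The class of $g_y$ is treated by reversing time.
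\end{proof}

\subsection{Lower semicontinuity}

Let $I\times I$ be a square in the coordinates $(x,y)$ of a section. A \emph{branch} is a Poincar\'e map along orbit segments in $O$, not necessarily a first return, of the form
$$R(a(x),y)=(x,b(y)),\qquad(x,y)\in I\times I,$$
where $a,b:I\to I$ are contracting $C^{1+\alpha}$ embeddings. Invariance of $\omega$ reads
\begin{equation}\label{e.area}
w(a(x),y)\,a'(x)=w(x,b(y))\,b'(y).
\end{equation}
In particular, $a$ and $b$ have the same derivative at their fixed points, which we call the \emph{multiplier} of $R$. Compositions of branches are branches.

For a finite family $\cF$ of branches, let $A$ and $B$ be the attractors of the maps $a$ and of the maps $b$. Bi-infinite sequences in $\cF$ determine orbits through $A\times B$. We denote their union by $K(\cF)$ and put $\Top(\cF)=\max_{K(\cF)}f$.

A \emph{regular system} is a finite family of at least two increasing, contracting $C^{1+\alpha}$ embeddings of a compact interval into itself, with disjoint images. We call $\cF$ \emph{regular} if its maps $a$ and its maps $b$ both form regular systems.

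\begin{proposition}\label{p.horseshoe}
Let $0<d<h/\chi$. There is a semigroup $\cR$ of branches on a square such that:
\begin{itemize}
\item[(i)] $K(\cF)\subset\Lambda$ and $\Top(\cF)<t_1$ for every finite $\cF\subset\cR$;
\item[(ii)] for each $t'<t_1$, there is a branch in $\cR$ all of whose orbit segments meet $\{f>t'\}$;
\item[(iii)] $\cR$ contains a regular family of $N+1\ge3$ branches, all with $a',b'\ge N^{-1/d}$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $0<\gamma<1$ with $(h-\gamma)/(\chi+\gamma)>d$. By Proposition \ref{p.slow}, there are $c,\rho_1>0$ and a set $G\subset Z$ of positive measure on which
\begin{equation}\label{e.margin}
t_1-f(\phi^sz)\ge ce^{-\lambda|s|}\qquad(s\in\R),
\end{equation}
and on which the second bound in \eqref{e.BK} and the bound $\|D\phi^n|E^u\|\le e^{(\chi+\gamma)n}$ hold for $n\ge n_0$. Take a square $[-\rho,\rho]^2$ centred at a point of $\supp(\mu|_G)$, with $\rho$ much smaller than $c$ and $\rho_1$. Let $\hat G$ be the set of points of $G$ that reach $[-\rho/2,\rho/2]^2$ in a time of absolute value at most $\rho$, and let $E$ be the set of points so reached. Then $\mu(\hat G)>0$, and \eqref{e.margin} holds on $E$ with constant $c/2$.

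By uniform hyperbolicity, each long orbit segment from $q\in E$ to $\phi^Tq\in E$ defines a branch, with $|a'|$ and $|b'|$ comparable to $\|D\phi^T|E^u(q)\|^{-1}$. The orbit segments of this branch have length $T+O(\rho)$ and stay $O(\rho)$-close to that of $q$ at equal times. More precisely, each of their points lies within
\begin{equation}\label{e.shadow}
C\rho\,e^{-\lambda\min\{s,T-s\}}
\end{equation}
of $\phi^sq$ for some $s\in[0,T]$, with $C$ independent of $\rho$ and $T$. Let $\cR$ be the semigroup generated by these branches.

Apply \eqref{e.margin} at the nearer end of the segment and compare it with \eqref{e.shadow}. Since $\rho\ll c$, we get $f\le t_1-\frac c4e^{-\lambda T/2}$ on all the segments of the branch. They also stay close to $Z$, so (i) follows.

For (ii), take $q\in E$ whose forward orbit is dense in $Z$ and returns to $E$ infinitely often. Choose a large $s$ with $f(\phi^sq)>(t'+t_1)/2$, then a return time $T>2s$, and use \eqref{e.shadow}.

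For (iii), there are arbitrarily large $n$ with $\mu(\hat G\cap\phi^{-n}\hat G)\ge\mu(\hat G)^2/2$. By \eqref{e.BK}, a maximal $(n,\rho_1)$-separated subset of this intersection has at least $c'e^{(h-\gamma)n}$ points. Each gives a branch with $|a'|,|b'|\ge c'e^{-(\chi+\gamma)n}$. These branches have disjoint domains and disjoint images, since otherwise two of the separated segments would be $O(\rho)$-close throughout. Keep at least half of them, with the same sign of $a'$, and take all compositions of two. For large $n$ this family satisfies (iii).
\end{proof}

Fix one branch $R_0$ of the family in (iii), and let $\cF_0$ consist of the other $N$. Both attractors of $\cF_0$ have dimension at least $d$.

\begin{proposition}\label{p.cont}
If $f$ is admissible, then $D$ is continuous and $d_f=2D$.
\end{proposition}

\begin{proof}
Suppose that $D(t)>0$, let $0<d<D(t)$, and choose $\mu$ on $\Lambda_t$ with $h/\chi>d$. Then $t_2=\Top(\cF_0)<t_1\le t$, and $\Lambda_{t_2}$ meets a section in a set containing $A\times B$, of dimension at least $2d$. Hence $\dim\Lambda_t\ge1+2d$, and Lemma \ref{l.box} gives $D(t_2)\ge d$. So $D$ is left continuous at $t$ and $d_f(t)\ge2D(t)$. Both facts are trivial when $D(t)=0$. Lemma \ref{l.box} and Proposition \ref{p.upper} give the rest.
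\end{proof}

\subsection{Two dimension formulas}

In this subsection $(a_i)$ and $(b_j)$ are regular systems on $I$, with attractors $A$ and $B$. We write $a_\bi$ for the composition along a word $\bi$, and call $a_\bi(A)$ a cylinder. By bounded distortion, the functions $\log a_\bi'$ and $\log b_\bj'$ are uniformly $\alpha$-H\"older. Let $\cL_A$ and $\cL_B$ be the sets of logarithms of the derivatives of the maps $a_\bi$ and $b_\bj$ at their fixed points.

\begin{theorem}[{\cite[Theorem 1.4 and Corollary 1.5]{HS}}]\label{t.HS}
If $\cL_A-\cL_B$ is dense in $\R$, then $\dim(A+B)=\min\{1,\dim A+\dim B\}$.
\end{theorem}

A measure $m$ is \emph{Ahlfors $(\sigma,C)$-regular} if $C^{-1}r^\sigma\le m(B(z,r))\le Cr^\sigma$ for $z\in\supp m$ and $0<r\le\operatorname{diam}\supp m$. For $\theta\in S^1$ put $\pi_\theta(z)=\theta\cdot z$. Let $\mathcal N_\delta$ denote the covering number by open intervals of length $\delta$.

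\begin{theorem}[{\cite[Theorem 1.3]{Or}}]\label{t.Or}
Given $C>0$, $\sigma,\sigma'\in(0,1]$ and $0\le\xi<\sigma$, there is $\kappa>0$ such that the following holds for all sufficiently small $\delta$, depending only on these data. Let $m$ be Ahlfors $(\sigma,C)$-regular on $\R^2$, and let $\nu$ be a probability on $S^1$ with $\nu(B(\theta,r))\le Cr^{\sigma'}$ for all $\theta$ and $r$. Then there is $\theta\in\supp\nu$ such that $\mathcal N_\delta(\pi_\theta E)\ge\delta^{-\xi}$ for every Borel set $E\subset B(0,1)$ with $m(E)\ge\delta^\kappa$.
\end{theorem}

We pass to nonlinear maps with trees, in the manner of \cite{PS} and of the semicontinuity results of \cite{HS}.

\begin{lemma}\label{l.tree}
Let $F$ be a continuous real function. Consider a rooted tree whose vertices are pairs $(\mathcal Q,r)$, with $\mathcal Q$ a nonempty compact set and $r>0$. Suppose that each vertex has at least $\delta^{-\xi}$ children $(\mathcal Q',\delta r)$, with $\mathcal Q'\subset\mathcal Q$, whose images under $F$ are at mutual distance at least $\delta r$. Here $\delta$ may depend on the vertex, but ranges over a finite subset of $(0,1)$. Then the image of the root has dimension at least $\xi$.
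\end{lemma}

\begin{proof}
Divide mass equally among children, so that a vertex $(\mathcal Q,r)$ receives mass $O(r^\xi)$. An interval of length $l$ meets the image of at most one child of each vertex with $\delta r>l$. So it has mass $O(l^\xi)$ for the limit measure.
\end{proof}

\begin{lemma}\label{l.nonres}
Suppose that $\cL_A-\cL_B$ is dense. Given $\xi<\min\{1,\dim A+\dim B\}$ and $C_1\ge1$, there is $\eta>0$ with the following property. Let $l(x,y)=px+qy$ with $C_1^{-1}\le|p|,|q|\le C_1$. If $F-l$ is $\eta$-Lipschitz on a relatively open subset $J$ of $I\times I$ meeting $A\times B$, then $\dim F(J\cap(A\times B))\ge\xi$.
\end{lemma}

\begin{proof}
We use the supremum norm on $\R^2$. For $z\in A\times B$ and small $r$, let $\mathcal Q(z,r)=a_\bi(A)\times b_\bj(B)$ be the product of the largest cylinders of diameter at most $r$ containing the coordinates of $z$. Consider all the functions $r^{-1}l(a_\bi(x),b_\bj(y))$ so obtained, normalized to vanish at a fixed point. By bounded distortion, their closure $\mathcal G$ in $C^1$ is compact. It consists of functions $g_1(x)+g_2(y)$, where $g_1,g_2$ are $C^{1+\alpha}$ embeddings.

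Conjugating by $g_1$ and $g_2$ preserves multipliers, and suitable iterates of the conjugated systems are regular. So Theorem \ref{t.HS} applies to $g_1(A)+g_2(B)$. Put $C_2=4C_1+4$. For each $g\in\mathcal G$ there are then $\delta<1/2$ and at least $\delta^{-\xi}$ points of $A\times B$ whose $g$-values are more than $C_2\delta$ apart. This is an open condition on $g$, so finitely many values of $\delta$ suffice. Let $\eta$ be the smallest.

Each $\mathcal Q(z,r)\subset J$ thus contains at least $\delta^{-\xi}$ points $z_i$ whose $F$-values are more than $(C_2-1)\delta r$ apart. The sets $F(\mathcal Q(z_i,\delta r))$ have diameter at most $(2C_1+1)\delta r$, so they are $\delta r$ apart. Apply Lemma \ref{l.tree}.
\end{proof}

\begin{lemma}\label{l.res}
Suppose that both systems have $N$ maps, and that $a_i'=\zeta$ on $A$ and $b_j'=\zeta$ on $B$ for all $i,j$. Assume that $\sigma=2\log N/\log(1/\zeta)\le1$. Let $H$ be $C^1$ with nonzero gradient on an open set $J$. If the directions of $\nabla H$ on $J\cap(A\times B)$ form a set of positive dimension, then $\dim H(J\cap(A\times B))=\sigma$.
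\end{lemma}

The sets $A$ and $B$ need not be self-similar, because nothing is assumed about the derivatives in the gaps.

\begin{proof}
Only the lower bound needs proof. Fix $0<\xi<\xi'<\sigma$ and a Frostman probability $\nu$ of positive exponent on a compact set of these directions. For a pair $\beta=(\bi,\bj)$ of words of the same length $|\beta|$, put $T_\beta=a_\bi\times b_\bj$. The uniform Bernoulli measure $m$ on $A\times B$ is Ahlfors $\sigma$-regular, and the maps $\zeta^{-|\beta|}T_\beta$ are uniformly bi-Lipschitz. So the images of $m$ under these maps are Ahlfors regular with a uniform constant, and have uniformly bounded diameter.

Take $n$ large, put $\delta=\zeta^n$, and let $\Omega$ be the set of pairs of words of length $n$. Call $(\beta,\beta')\in\Omega^2$ \emph{good for $\theta$} if
$$\mathcal N_\delta\Big(\pi_\theta\Big(\delta^{-2}\,T_\beta T_{\beta'}\bigcup_{\beta''\in\Omega'}T_{\beta''}(A\times B)\Big)\Big)\ge\delta^{-\xi'}$$
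for every $\Omega'\subset\Omega$ with $|\Omega'|\ge|\Omega|/2$. For large $n$, each pair is good outside a set of directions of $\nu$-measure at most $1/16$. Otherwise, the normalized restriction of $\nu$ to a compact set of bad directions would contradict Theorem \ref{t.Or}, applied after a fixed rescaling and with an exponent in $(\xi',\sigma)$. By Fubini's theorem, there is $\theta\in\supp\nu$ for which at least $15/16$ of the pairs are good.

Let $\Omega_0$ be the set of $\beta$ such that $(\beta,\beta')$ is good for at least $3/4$ of the $\beta'$. Then $|\Omega_0|\ge\frac34|\Omega|$. So for $\beta\in\Omega_0$ the set
$$\Omega(\beta)=\{\beta'\in\Omega_0:(\beta,\beta')\text{ is good}\}$$
contains at least half of $\Omega$.

After multiplying $H$ by a constant, we have $\nabla H=\theta$ at some point of $J\cap(A\times B)$. Choose $\beta_0$ such that $T_{\beta_0}(I\times I)\subset J$ and $|\nabla H-\theta|\le\delta$ on this rectangle. Our vertices will be of the form
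$$\big(T_{\beta_0}T_{\beta_1}\cdots T_{\beta_j}(A\times B),\ r\big),\qquad r=\zeta^{|\beta_0|}\delta^j,\quad j\ge2,$$
with $\beta_1\in\Omega_0$ and $\beta_{i+1}\in\Omega(\beta_i)$ for $i\geq1$.

Given such a vertex, put $T=T_{\beta_0}\cdots T_{\beta_{j-2}}$. On $A\times B$ we have $DT=r\delta^{-2}\,\mathrm{Id}$. The rectangle $T_{\beta_{j-1}}T_{\beta_j}(I\times I)$ has diameter $O(\delta^2)$, and $2\alpha\ge1$. So $DT=r\delta^{-2}(\mathrm{Id}+O(\delta))$ on it, by bounded distortion. For $z,z'$ in this rectangle we get
$$H(Tz)-H(Tz')=r\big(\pi_\theta(\delta^{-2}(z-z'))+O(\delta)\big),$$
with constants independent of $n$ and $j$.

Now use that $(\beta_{j-1},\beta_j)$ is good, with $\Omega'=\Omega(\beta_j)$. The possible children have $H$-images of diameter $O(\delta r)$. Hence we can select at least $c\delta^{-\xi'}\ge\delta^{-\xi}$ of them whose images are $\delta r$ apart. Lemma \ref{l.tree} concludes.
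\end{proof}

\subsection{Lower bound for the Lagrange spectrum}\label{ss.lagrange}

We return to the branches of Proposition \ref{p.horseshoe}.

\begin{lemma}\label{l.insert}
Let $\cF\subset\cR$ be finite, with attractors $A,B$. Let $R\in\cR$, with first map $a_R$, be a branch all of whose segments meet $\{f>t'\}$, where $t'>\Top(\cF)$. There is $s_0$ such that
$$F(x,y)=\max_{|s|\le s_0}f\big(\phi^s(a_R(x),y)\big)$$
maps $A\times B$ into $L_f\cap(-\infty,t_1)$. For $(x,y)\in A\times B$, the maximum is attained only at summits, with $|s|<s_0$.
\end{lemma}

\begin{proof}
The point $z=(a_R(x),y)$ has the past of $y$, then follows $R$, and then has the future of $x$. Its orbit approaches $K(\cF)$ in both directions, uniformly in $(x,y)\in A\times B$. So $f(\phi^sz)<t'$ for $|s|\ge s_0$, for a suitable $s_0$. Therefore $F(x,y)=m_f(z)$, and this number lies in $(t',t_1)$ by Proposition \ref{p.horseshoe}(i).

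Concatenate longer and longer central blocks of the itinerary of $z$. This gives a point of $\Lambda$ whose $\omega$-limit set contains $z$, and is contained in the union of $K(\cF)$ and the orbit of $z$. Its Lagrange value is $F(x,y)$.
\end{proof}

For a regular family, \eqref{e.area} gives $\cL_A=\cL_B=:\cL$. We call the family \emph{resonant} if $\cL\subset c\Z$ for some $c>0$. If it is not resonant, then $\cL-\cL$ is dense. Indeed, $\cL$ is closed under positive integer multiples, and the ratios of its elements to a fixed one include either an irrational number or rationals with unbounded denominators.

\begin{lemma}\label{l.flat}
Let $\cF$ be regular and resonant. After separate $C^{1+\alpha}$ changes of $x$ and of $y$, each $a_i'$ is locally constant on $A$, each $b_i'$ is locally constant on $B$, and $w$ is locally constant on $A\times B$.
\end{lemma}

\begin{proof}
Linearize $a_1$ by its Koenigs coordinate, which is $C^{1+\alpha}$ on $I$, so that its fixed point is $0$. If $x_n$ is the fixed point of $a_\bi a_1^n$, resonance gives $\log a_\bi'(a_1^nx_n)\in c\Z$. Letting $n\to\infty$, we get $\log a_\bi'(0)\in c\Z$ for all $\bi$. By the chain rule, $\log a_i'\in c\Z$ at the points $a_\bi(0)$, which are dense in $A$. So there is $k$ such that each $a_i'$ is constant on the cylinders of depth $k$. The same argument applies to $B$.

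Let $x,x'$ lie in one cylinder of depth $k$, and let $y=b_i(y_1)\in B$. By \eqref{e.area},
$$\frac{w(x,y)}{w(x',y)}=\frac{w(a_i(x),y_1)}{w(a_i(x'),y_1)}.$$
Iterating and using the continuity of $w$, we see that this ratio is $1$. The argument in the variable $y$ is symmetric.
\end{proof}

\begin{proposition}\label{p.lagrange}
Assume either that we are in the setting of Theorem \ref{t.A} and $f$ is a $C^2$ admissible function twisting at all summits of level less than $t_1$, or that we are in the setting of Theorem \ref{t.B}. Then
$$\dim\big(L_f\cap(-\infty,t_1)\big)\ge\min\{1,2h/\chi\}.$$
\end{proposition}

\begin{proof}
Fix $d<h/\chi$ and $\cR,R_0,\cF_0$ as above. It suffices to obtain the lower bound $\min\{1,2d\}$. Take $t'\in(\Top(\cF_0),t_1)$ and a branch $S$ as in Proposition \ref{p.horseshoe}(ii). Put
$$R_*=R_0SSR_0,\qquad\cF_1=\cF_0\cup\{R_*\}.$$
The family $\cF_1$ is regular. We choose the data of Lemma \ref{l.insert} as follows.
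\begin{itemize}
\item If $\cF_1$ is not resonant, take $\cF=\cF_1$, and let $R$ be a branch whose segments all rise above some level in $(\Top(\cF_1),t_1)$.
\item If $\cF_1$ is resonant, take $\cF=\cF_0$ and $R=R_*$.
\end{itemize}
In both cases $\dim A,\dim B\ge d$, and we must estimate $\dim F(A\times B)$.

\smallskip
\emph{Step 1: local form of $F$ when $f$ twists.} Let $A'\subset A$ and $B'\subset B$ be nonempty perfect sets. At a point of $A'\times B'$, the maximum defining $F$ is attained at finitely many times, since $f_{ss}<0$ at each of them. Near this point, $F$ is thus the maximum of finitely many local maximum functions $H$. Each is a $C^2$ function with $\tau(H)\ne0$, defined on part of the section of one of the fixed boxes. We transport the coordinates $(x,y)$ to that section, using $a_R$ and the flow. They still straighten the two foliations there, and $\omega$ has density
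$$w_R(x,y)=w(a_R(x),y)\,a_R'(x).$$

By Baire's theorem, there is an open set $J$ meeting $A'\times B'$ such that $F$ equals a single $H$ on $J\cap(A'\times B')$. Suppose that $P=UH$ vanished on a nonempty open part of this set. Since $A'$ and $B'$ are perfect, $dP$ would vanish there too, and then $\tau(H)=0$. The same applies to $Q=VH$. Shrinking $J$, we may therefore assume that $PQ\ne0$ on $J$. Equivalently, $H_xH_y\ne0$ on $J$.

\smallskip
\emph{Step 2: $f$ twists and $\cF_1$ is not resonant.} Use Step 1 with $A'=A$ and $B'=B$. Near a point of $J\cap(A\times B)$, the function $H$ differs from its linear part by a function with arbitrarily small Lipschitz constant. Lemma \ref{l.nonres} gives $\dim F(A\times B)\ge\min\{1,2d\}$.

\smallskip
\emph{Step 3: $f$ twists and $\cF_1$ is resonant.} Use the coordinates of Lemma \ref{l.flat} for $\cF_1$, and let $k$ be a depth at which all the $a_i'$ and $b_i'$ are constant on cylinders. Since $R\in\cF_1$, the density $w_R$ is locally constant on $A\times B$.

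Consider the $N^{n-2k}$ words of length $n$ in $\cF_0$ that begin and end with $k$ copies of a fixed letter. On the attractors of the family they form, each of these compositions has $a'$ and $b'$ constant, equal to its multiplier. The multipliers lie in $e^{c\Z}\cap[N^{-n/d},1)$, a set with $O(n)$ elements. Keep the words with the most frequent multiplier, and discard some of them if necessary. We obtain systems as in Lemma \ref{l.res}, with attractors $A'\subset A$ and $B'\subset B$, for which $\sigma\le1$ and $\sigma\ge\min\{1,2d\}-o(1)$ as $n\to\infty$. Apply Step 1 to $A'\times B'$, and shrink $J$ so that $w_R$ is constant on $J\cap(A'\times B')$.

We have $Uy=Vx=0$ and $w_R\,(Ux)(Vy)=\omega(U,V)=1$. Hence
\begin{equation}\label{e.slope}
\frac{H_x}{H_y}=\frac PQ\,\frac{Vy}{Ux}=w_R\,\frac PQ\,(Vy)^2=\frac1{w_R}\,\frac PQ\,(Ux)^{-2}.
\end{equation}
The variational equations of the flows of $U$ and $V$ show that $Vy$ is $C^1$ along horizontal lines and $Ux$ is $C^1$ along vertical lines, with
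$$U\log|Vy|=c_2,\qquad V\log|Ux|=-c_1.$$
Consequently,
$$\Big(U\log\Big|\frac PQ(Vy)^2\Big|,\ V\log\Big|\frac PQ(Ux)^{-2}\Big|\Big)=\frac{\tau(H)}{PQ}\ne0.$$
By \eqref{e.slope}, the slope $H_x/H_y$ is therefore bi-Lipschitz on a small horizontal or vertical slice of $J\cap(A'\times B')$. So its values form a set of positive dimension. Lemma \ref{l.res} gives $\dim F(A\times B)\ge\sigma$, and we let $n\to\infty$.

\smallskip
\emph{Step 4: the setting of Theorem \ref{t.B}.} Up to separate changes of variables, $x$ and $y$ are the endpoints of the geodesic, and $w$ is a multiple of $(x-y)^{-2}$. If $\cF_1$ were resonant, Lemma \ref{l.flat} would give
$$(x-y)(x'-y')=(x-y')(x'-y)$$
for some $x\ne x'$ and $y\ne y'$. But the two sides differ by $(x-x')(y-y')$. So $\cF_1$ is not resonant.

Finitely many sheets of $u$, with finitely many critical points, describe $u$ along the geodesic segments used in $F$. The geodesics through a given point form a graph in the coordinates $(x,y)$. Hence some $(x_0,y_0)\in A\times B$ has a segment that avoids all these critical points. Near $(x_0,y_0)$ we can write $F=\max_\iota g_\iota$. Here $\iota$ ranges over a compact set of pairs (sheet, time), and $g_\iota$ and $\nabla g_\iota$ are jointly continuous. Call $\nabla g_\iota$ \emph{active} at a point if $g_\iota=F$ there. The set of active gradients is compact and depends upper semicontinuously on the point.

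At $(x_0,y_0)$, an active sheet has a local maximum along the geodesic, so its gradient on the surface is nonzero and normal to the geodesic. Nontrivial stable and unstable normal Jacobi fields never vanish. Therefore both components of all active gradients have absolute value in some interval $[C_1^{-1},C_1]$, on a neighbourhood of $(x_0,y_0)$. Given $\xi<\min\{1,2d\}$, take $\eta$ from Lemma \ref{l.nonres}.

On a horizontal line, the one-sided derivatives of $F$ are the largest and the smallest first components of the active gradients. The one-sided derivatives of a function can exist and differ at only countably many points. So there is $x_1\in A$ near $x_0$ such that these first components all agree at $(x_1,y_0)$. Likewise there is $y_1\in B$, arbitrarily near $y_0$, such that the second components all agree at $(x_1,y_1)$. By upper semicontinuity, we can arrange that all active gradients on a small square around $(x_1,y_1)$ are within $\eta$ of a single linear form $l$, itself an active gradient. Then $F-l$ is $\eta$-Lipschitz on this square, and Lemma \ref{l.nonres} gives $\dim F(A\times B)\ge\xi$.
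\end{proof}

\subsection{End of proof of Theorems \ref{t.A} and \ref{t.B}}

In both theorems $f$ is admissible, so $d_f=2D$ is continuous by Proposition \ref{p.cont}. Proposition \ref{p.upper} gives the upper bounds in \eqref{e.main}. Applying Proposition \ref{p.lagrange} to measures on $\Lambda_t$ gives the lower bound for all $t$ in Theorem \ref{t.B}, and for $t\le t_0$ when $f\in\cH$. In the latter case, by condition (ii), either the dimensions already equal $1$ at $t_0$, or all the sets involved are constant for $t\ge t_0$. Thus \eqref{e.main} holds for all $t$.

It remains to study $\cH$. We write $D_f$ to show the dependence on $f$. If $|\tilde f-f|\le\eta$ on $\Lambda$, then
\begin{equation}\label{e.sandwich}
\{m_f\le t-\eta\}\subset\{m_{\tilde f}\le t\}\subset\{m_f\le t+\eta\}.
\end{equation}

\emph{Openness.} Let $f\in\cH$ and let $f_n\to f$ in $C^2$. For large $n$, the critical points of $f_n$ in $\Lambda$ are nondegenerate. Condition (ii) persists with the same $t_0$, by \eqref{e.sandwich} and the continuity of $D_f$. Any limit of summits of $f_n$ of level at most $t_0$ is a summit of $f$ of level at most $t_0$. Since twisting is an open condition, (i) persists too.

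\emph{Density.} After a first perturbation, $f$ is $C^\infty$ and Morse near $\Lambda$, so $D_f$ is continuous. If $\Delta(\Lambda)\le1/2$, take $Y=\Lambda$ and $t_0>\max_\Lambda f$. Otherwise, choose $t_0$ and $\eta>0$ with
$$1/2<D_f(t_0-\eta)\le D_f(t_0+\eta)<3/5,$$
and take $Y=\{m_f\le t_0+\eta\}$. By Lemma \ref{l.box}, the upper box dimension of $Y$ is less than $11/5<3\alpha$. For small $g$, the function $f+g$ satisfies (ii), and its summits of level at most $t_0$ lie in $Y$, by \eqref{e.sandwich}. Lemma \ref{l.sard} provides arbitrarily small $g$ with $f+g\in\cH$. \qed

\subsection{Final remarks}

\begin{remark}[Diffeomorphisms]\label{r.diffeo}
Let $K$ be a horseshoe of a $C^\infty$ diffeomorphism of a compact surface $S$ preserving an area form, and consider the suspension flow. Given $H_0\in C^k(S,\R)$, choose $f_0$ equal to $H_0(q)-Cs^2$ for $|s|\le1/4$ and smaller than $\min H_0$ elsewhere, with $C$ large.

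For $f$ near $f_0$, the function $H_f(q)=\max_{|s|\le1/4}f(q,s)$ is $C^k$ and has the same spectra as $f$. The map $f\mapsto H_f$ is continuous. It is also open, since adding a function of $q$ to $f$ on $\{|s|\le1/4\}$ adds that function to $H_f$. By Theorem \ref{t.A}, for an open and dense set of $H\in C^k(S,\R)$, both spectra have dimension $\min\{1,\dim\{m_H\le t\}\}$ below $t$, and this is continuous in $t$.
\end{remark}

\begin{remark}[Some condition on $f$ is needed]\label{r.f}
Suppose that $\dim\Lambda>1$, and take a smooth $f\in\cH$. Let $t_*$ be the last point at which $\min\{1,d_f\}$ equals half its maximum. Let $\psi$ be smooth, zero on $(-\infty,t_*]$, and with $\psi'>0$ on $(t_*,\infty)$. Then $L_{\psi\circ f}=\psi(L_f)$. The part of this set below $t$ is empty for $t\le0$, and has dimension at least $d_f(t_*)>0$ for $t>0$.
\end{remark}

\begin{remark}[Conservativity is needed]\label{r.vol}
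Discontinuities for non-conservative maps are studied in \cite{Vi}. Here is an example in which they occur for an open set of functions.

Take an affine horseshoe with four increasing branches on $[0,1]^2$. Let $a_1,a_2$ have ratio $1/16$, let $b_3,b_4$ have ratio $1/17$, and let the other four maps have ratio $2^{-30}$. Order the images from left to right as $a_1,a_2,a_3,a_4$ and $b_3,b_4,b_1,b_2$, with $a_1(0)=b_3(0)=0$. Group the symbols into the classes $\{1,2\}$ and $\{3,4\}$. Let $H_0$ equal $0$ on the rectangles of transitions within a class, $1/2$ on those from $\{1,2\}$ to $\{3,4\}$, and $1+x+y$ on the convex hull of those from $\{3,4\}$ to $\{1,2\}$.

Let $H$ be $C^1$-close to $H_0$, and put $t_*=H(0,0)$. An orbit with $\ell_H<t_*$ eventually stays in one class, so
$$\dim(L_H\cap(-\infty,t_*))\le1/4+1/30.$$
Let $A$ be the attractor of $a_1,a_2$ and $B$ that of $b_3,b_4$. The concatenation used in Lemma \ref{l.insert} shows that $H(A\times B)\subset L_H$. Since $\log16/\log17$ is irrational, Lemma \ref{l.nonres} applies near $(0,0)$ and gives
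$$\dim(L_H\cap(-\infty,t))\ge1/4+\log2/\log17>0.49\qquad(t>t_*).$$
Suspending as in Remark \ref{r.diffeo}, we obtain a flow and a $C^2$-open set of functions for which the dimension jumps.
\end{remark}

\end{document}
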